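\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\veps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ol}{\overline}
\newcommand{\wti}{\widetilde}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
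\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for a generic NLS]{Soliton resolution for radial
solutions of the NLS with a generic local non-linearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-linear Schr\"odinger equation, soliton resolution, exponential decay}
\subjclass[2020]{35Q55, 35B40, 35B41}

\begin{abstract}
We prove that, for a Baire generic function $f$, every radial solution of
$i\partial_tu+\Delta u+f(|u|^2)u=0$ on $\R^3$ which stays bounded in $H^1$
is the sum of a standing wave profile, a free wave, and an error tending to
zero in $\dot H^1$. There is no smallness condition, no spectral
hypothesis, and no dependence of the equation on $x$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a real-valued $f\in C^\infty((0,\infty))$, we study radial solutions of
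the non-linear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:NLS}
 i\partial_tu+\Delta u+f(|u|^2)u=0\qquad\text{on }\R^3 .
\end{equation}
Fix $\gamma_0>3/4$ and $0<\gamma_1<2$. We require
\begin{itemize}
\item[A.] $|f(s)|+|sf'(s)|=o(s^{\gamma_0})$ as $s\to0$,
\item[B.] $|f(s)|+|sf'(s)|=o(s^{\gamma_1})$ as $s\to\infty$.
\end{itemize}
These functions form a Fr\'echet space $\calF$ under the seminorms of
$C^\infty((0,\infty))$ together with
\[
 \sup_{s\le1}s^{-\gamma_0}\big(|f|+|sf'|\big)
 +\sup_{s\ge1}s^{-\gamma_1}\big(|f|+|sf'|\big).
\]
A property is \emph{generic} if it holds on a dense $G_\delta$ set. A
\emph{standing wave} is a solution $e^{i\omega t}\phi$ with $\omega\in\R$
and a radial \emph{profile} $\phi\in H^1$. We allow $\phi=0$.

Linearizing \eqref{eq:NLS} at a standing wave gives the non self-adjoint
matrix Schr\"odinger operator whose eigenfunctions were shown to decay
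exponentially by Hundertmark and Lee \cite{HL}. Its spectral theory was
developed in order to prove that solutions close to standing waves converge
to standing waves, up to radiation, see \cite{BP,Cu,RSS,Schlag}. It has
advanced a great deal recently: embedded eigenvalues at ground states were
excluded in one dimension in \cite{CGP}, and for all subcritical powers in
\cite{Kim}, after work of Li and Yang on the cubic case. Behind this
activity stands the soliton resolution conjecture, which predicts the same
behavior for large solutions, see \cite{Soffer,Tao04}. Komech has
conjectured that attraction to standing waves holds for all finite energy
solutions of a generic gauge invariant equation, see \cite{CKK}.

Our main result is the radial soliton resolution for a generic equation of
the form \eqref{eq:NLS}.

\begin{thm}\label{thm:resolution}
For generic $f\in\calF$ the following holds. Let $u\in C([0,\infty);H^1)$
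be a radial solution of \eqref{eq:NLS} with
$\sup_{t\ge0}\norm{u(t)}_{H^1}<\infty$. Then there are $u_+\in H^1$ and
standing wave profiles $\phi_t$, bounded in $H^1$, such that
\begin{equation}\label{eq:resolution}
 \lim_{t\to\infty}\big\Vert\nabla\big(u(t)-\phi_t-e^{it\Delta}u_+\big)\big\Vert_2=0 .
\end{equation}
\end{thm}

\begin{remark}
(i) If $\gamma_1\le2/3$, conservation of mass and energy makes every $H^1$
solution global and bounded. The theorem then describes \emph{all} radial
$H^1$ solutions.\\[0.2em]
(ii) The closest earlier result is due to Tao \cite{Tao04}. For the cubic
equation he obtained \eqref{eq:resolution} with a smooth, decaying, but
otherwise unidentified function in place of $\phi_t$. Related
decompositions are given in \cite{Tao07,LiuSoffer,Jia}. The localized part
has been identified for large solutions of integrable equations, see for
example \cite{BJM}, of the self-dual Chern--Simons--Schr\"odinger equation
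\cite{KKO}, and of energy-critical wave equations \cite{DKM,JL}. We know of
no earlier result of this kind for any equation \eqref{eq:NLS} which has
non-zero standing waves. See \cite{HJW} for a recent account of the
problem.\\[0.2em]
(iii) For suitable $\gamma_0,\gamma_1$, the space $\calF$ contains the
non-linearity $|u|^{p-1}u$ for any given $5/2<p<5$. So the theorem applies
to arbitrarily small perturbations of the focusing cubic equation. It does
not decide the conjecture for the cubic equation itself, or for any other
prescribed $f$.\\[0.2em]
(iv) The error in \eqref{eq:resolution} tends to zero in $L^q$ for
$2<q\le6$. As in \cite{Tao04}, we make no claim in $L^2$. Nor do we claim
that $\phi_t$ converges up to a phase.
\end{remark}

Call a radial solution $u\in L^\infty(\R;H^1)$ \emph{non-radiating} if
$e^{-it\Delta}u(t)\to0$ weakly as $t\to\pm\infty$. Every radial solution
with precompact orbit is non-radiating, in particular every periodic or
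almost periodic breather. Theorem \ref{thm:resolution} is a consequence of
the following rigidity theorem.

\begin{thm}\label{thm:rigidity}
For generic $f\in\calF$, every non-radiating solution is a standing wave.
\end{thm}

The difficulty is that we may vary only one function of one variable,
while nothing is known about the time dependence of $u$. The proof has four
steps.

First, a singularity of $f$ at a level $s_0$ emits radiation whenever a
local extremum of $|u(t,\cdot)|^2$ passes through $s_0$. For generic $f$
this forces all extremal values to be constant in time (Section
\ref{sec:tame}), with a non-degenerate maximum at the origin (Section
\ref{sec:max}). Second, if $f$ vanishes near zero, such solutions decay
exponentially (Section \ref{sec:decay}). Third, exponentially decaying
solutions, even approximate ones, form a set of finite dimension (Section
\ref{sec:count}). This is a statement about the matrix operator of
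\cite{HL} with time dependent potentials. Fourth, one can change $f$ near
the maximal level so that the solution is almost unaffected away from the
origin, while $|u(t,0)|$ changes in arbitrarily many independent ways. A set
of finite dimension cannot compensate for all of these changes (Section
\ref{sec:rigidity}).

Several tools have known origins. The use of both Duhamel formulas in
Section \ref{sec:nonrad} is taken from \cite{Tao04,Tao07}. Studying the time
spectrum of limiting solutions goes back to \cite{KK}. Bounding a dimension
through volumes and traces is the method of \cite{CFT} for dissipative
equations. That oscillations of a localized state should be destroyed by
radiation is the idea behind the non-linear Fermi golden rule
\cite{Sigal,SW}.

\section{Non-radiating solutions and proof of Theorem \ref{thm:resolution}}
\label{sec:nonrad}

Throughout, $r=|x|$, $D=-i\partial_t$, and
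\[
 \calN(z)=f(|z|^2)z,\qquad \rho=|u|^2,\qquad U=ru,\qquad F=r\calN(u),
\]
so that $iU_t+U_{rr}=-F$ and $U(t,0)=0$. We extend $u$ evenly and $U$ oddly
to $r<0$. The \emph{spectrum} of a bounded function of $t$ is the support of
its Fourier transform; $e^{i\omega t}$ has spectrum $\{\omega\}$.

We use the standard $H^1$ theory \cite{Caz}. A radial solution bounded in
$H^1$ obeys $|u|\lesssim\min(r^{-1/2},r^{-1})$. It is bounded in
$L^2_tW^{1,6}_x$ and in $L^q_tL^\infty_x$, $q<4$, on unit time intervals,
and $\calN(u)$ is bounded in $L^1_x$. It is non-radiating if and only if
\begin{equation}\label{eq:duhamel}
 u(t)=i\int_{-\infty}^te^{i(t-s)\Delta}\calN(u(s))\,ds
     =-i\int_t^{\infty}e^{i(t-s)\Delta}\calN(u(s))\,ds .
\end{equation}
The parts $|t-s|>T$ of these integrals are $O(T^{-1/2})$ in $L^\infty$.

We also use \emph{unique continuation} in the following form
\cite{Isakov,SS}. Let $V$ be $C^1$ with bounded $V_{rr}$ on a rectangle
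$I\times J$, and let $|iV_t+V_{rr}|\le C|V|$. If $V=V_r=0$ on
$I\times\{r_0\}$ for some $r_0\in J$, then $V=0$ on $I\times J$.

Let $\calK_m(f)$ be the set of non-radiating solutions whose $H^1$ and
$L^\infty$ norms never exceed $m$. It depends only on $f|_{[0,m^2]}$. This
definition and the next lemma use only one derivative of $f$.

\begin{lemma}\label{lem:compact}
Every non-radiating solution lies in some $\calK_m(f)$. If $f_n\to f$ and
$u_n\in\calK_m(f_n)$, then a subsequence converges in $C_\loc(\R;L^4)$ to an
element of $\calK_m(f)$.
\end{lemma}

\begin{proof}
By Hardy's inequality,
$\norm{F_r}_{L^1(dr)}\lesssim\norm{\calN'(u)}_{L^2(dr)}\lesssim
1+\norm{u}_\infty^p$ with $p=\max(2\gamma_1-1,1)<3$. Now use
$\norm{u}_\infty\le\norm{U_r}_\infty$, formula \eqref{eq:duhamel}, and the
one-dimensional dispersive estimate. This gives
\[
 \norm{u(t)}_\infty\lesssim1+\int_{t-1}^t(t-s)^{-1/2}\norm{u(s)}_\infty^p\,ds .
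\]
So a uniformly local $L^q_t$ bound implies one in $L^{\tilde q}_t$ whenever
$1/\tilde q>p/q-1/2$. Starting with $q$ close to $4$, we reach
$\tilde q=\infty$ in finitely many steps.

The second claim follows from the compact embedding of radial $H^1$ into
$L^4$, the Arzel\`a--Ascoli theorem, and the uniform bound on the tails in
\eqref{eq:duhamel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resolution}, given Theorem \ref{thm:rigidity}]
Since $\calN(u)$ is bounded in $L^1$, the weak limit $u_+$ of
$e^{-it\Delta}u(t)$ exists. Let $t_n\to\infty$. Along a subsequence,
$u_n=u(t_n+\cdot)$ converges in $C_\loc(\R;L^4)$ to a solution $v$. Put
\begin{align*}
 w_n&=u(t_n)-e^{it_n\Delta}u_+=-i\int_0^\infty e^{-is\Delta}\calN(u_n)\,ds,\\
 w_n'&=u(t_n)-e^{it_n\Delta}u(0)=i\int_{-t_n}^0e^{-is\Delta}\calN(u_n)\,ds .
\end{align*}
Both converge weakly to $v(0)$. Hence $v$ satisfies \eqref{eq:duhamel} and
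is a standing wave. It suffices to prove
$\norm{\nabla w_n}_2\to\norm{\nabla v(0)}_2$. Because
$e^{-it_n\Delta}w_n\rightharpoonup0$, we have
$\norm{\nabla w_n}_2^2=\langle\nabla w_n,\nabla w_n'\rangle+o(1)$. Split
both integrals at $|s|=T$.

The parts $|s|\le T$ converge strongly in $\dot H^1$. Indeed, if
$\psi_n\rightharpoonup0$ in $H^1$, then
\[
 \int_{-T}^T\!\int|\calN'(u_n)|\,|\nabla u_n|\,|\nabla e^{is\Delta}\psi_n|\,dx\,ds\to0 .
\]
Here we use that $\calN'(u_n)$ is small in $L^{3/2}$ near the origin and
small in $L^\infty$ near infinity, together with the Strichartz estimates.
In between, $\nabla e^{is\Delta}\psi_n\to0$ in $L^2_\loc$ by local
smoothing.

Let $\vartheta=\min(1,2\gamma_0-1)>1/2$. The function $\nabla\calN(u_n)$ is
odd, and $|x|^\vartheta\nabla\calN(u_n)$ is bounded in $L^1$. On odd
functions the kernel of $e^{is\Delta}$ is bounded by
$|s|^{-3/2}|\sin(x\cdot y/2s)|$. So the pairing of the two parts $|s|>T$ is
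$O(T^{1/2-\vartheta})$, uniformly in $n$, and the same holds for $v$. Let
$n\to\infty$ and then $T\to\infty$.
\end{proof}

The rest of the paper is devoted to Theorem \ref{thm:rigidity}. Let
$\calG$ be the Fr\'echet space of those $f\in\calF$ which are smooth on
$[0,1]$ and vanish to infinite order at $0$, with the seminorms of
$C^\infty([0,1])$ added. Let $\calG_\delta$ be the closed subspace of
functions vanishing on $[0,\delta]$. Then $\bigcup_{\delta>0}\calG_\delta$
is dense in $\calG$, and $\calG$ is dense in $\calF$. We work in these
smaller spaces until the very last step.

\begin{lemma}\label{lem:regular}
Let $K\ge4$, let $\calN$ be of class $C^{K-1,1}$ with $\calN(z)=O(|z|^3)$,
and let $u\in\calK_m(f)$. Then $\partial_t^jU$, $j\le K$, and all
derivatives of $u$ of order at most $K-3$ are bounded, in terms of $m$ and
the norm of $\calN$ on $\{|z|\le m\}$. If $\calN$ is smooth near $0$, then
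$u$ is smooth for large $r$.
\end{lemma}

\begin{proof}
Insert a factor $e^{-\veps|t-s|}$ in \eqref{eq:duhamel}, take the Fourier
transform in $t$, and let $\veps\to0$. As distributions in $\omega\ne0$,
\[
 \widehat U(\omega,r)=\int_0^\infty
 \frac{e^{-\kappa|r-r'|}-e^{-\kappa(r+r')}}{2\kappa}\,\widehat F(\omega,r')\,dr',
 \qquad\kappa^2=\omega .
\]
Here $\kappa>0$ if $\omega>0$. If $\omega=-\xi^2$, the two formulas in
\eqref{eq:duhamel} give both choices $\kappa=\pm i\xi$. Comparing them, we
get $\int_0^\infty\sin(\xi r')\widehat F\,dr'=0$, and hence
\begin{equation}\label{eq:volterra}
 \widehat U(-\xi^2,r)=-\int_r^\infty\frac{\sin\xi(r'-r)}{\xi}\,
 \widehat F(-\xi^2,r')\,dr' .
\end{equation}
Let $P_N$ be a smooth cut-off to $|\omega|\sim N\ge1$. By Bernstein's
multiplier lemma, the norm of $P_Ne^{-\kappa d}$ on $L^\infty_t$ is
$O(e^{-c\sqrt Nd})$ for $\omega>0$ and $O((1+\sqrt Nd)^{1/2})$ for
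$\omega<0$. These bounds also justify the limit $\veps\to0$. Therefore
\begin{equation}\label{eq:gain}
 \norm{P_NU}_{L^\infty_{t,r}}\lesssim
 N^{-1/4}\norm{\langle r\rangle^2P_NF}_{L^\infty_{t,r}} .
\end{equation}
Moreover, if $g(0)=0$, then
\begin{equation}\label{eq:divide}
 \norm{g/r}_\infty\le\norm{g'}_\infty\lesssim\norm{g}_\infty+\norm{g''}_\infty .
\end{equation}

Now $\partial_t^kF$ is a sum of terms
\begin{equation}\label{eq:faa}
 \calN^{(l)}(u)\big(\partial_t^{k_1}U,\partial_t^{k_2}u,\dots,\partial_t^{k_l}u\big),
 \qquad k_1+\dots+k_l=k,
\end{equation}
in which we put the factor $r$ on the highest derivative. We argue by
induction on the H\"older exponent in $t$, uniformly in $r$. Suppose that
$U\in C^s_t$ with $s<K$ not an integer. If $s>1$, then $u\in C_t^{s-1}$ by
\eqref{eq:divide} and the equation. In either case \eqref{eq:faa} gives
$\langle r\rangle^2F\in C^s_t$, and \eqref{eq:gain} gives
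$U\in C_t^{s+1/4}$. So $U\in C^K_t$. The derivatives in $x$ are then
controlled by elliptic regularity for $\Delta u=-iu_t-\calN(u)$.

Finally, the contribution of $r'<r-d$ to $P_NU(\cdot,r)$ is $O(N^{-\infty})$
for each $d>0$. So the induction can be continued indefinitely for large
$r$, where $|u|$ is small.
\end{proof}

In particular, for $f_n\to f$ in $\calG$ the convergence in Lemma
\ref{lem:compact} holds in $C^\infty_\loc$. The \emph{hull} of $u$ is the
closure of its time translates. It is a compact subset of $\calK_m(f)$.

\section{Conservation of the extremal values}\label{sec:tame}

We say that $u$ has \emph{finite order} if at every point $(t,r)$ some
derivative $\partial_r^k\rho$, $k\ge1$, is non-zero. The following lemma is
proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:order}
For generic $f\in\calG$, all non-zero non-radiating solutions have finite
order.
\end{lemma}

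\begin{lemma}\label{lem:level}
For generic $f\in\calG$ the following holds. If $u$ is non-radiating and
$s_0>0$ is a regular value of $\rho:\R^2\to\R$, then the function $t$ has no
local extremum on the curve $\{\rho=s_0\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a singular perturbation.}
The map $f\mapsto\calK_m(f)$ is upper semicontinuous on $\calG$, with
compact values in the metric space $C^\infty_\loc$. By Fort's theorem
\cite{Fort}, such a map is continuous at a generic point. Let $f_*$ be a
point of continuity for all $m$ at which Lemma \ref{lem:order} holds.
Suppose the claim fails for $u_*\in\calK_m(f_*)$ and $s_0$.

Call a point of the level curve \emph{horizontal} if $\rho_r=0$ there. Near
a horizontal point with coordinate $r_j$ the curve is a graph $t=T_j(r)$,
and $T_j-T_j(r_j)$ vanishes at $r_j$ to a finite order $k_j\ge2$. In a
compact time interval around the given extremum, these orders are bounded
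by some $k$, and one of them is even. Both facts, and the regularity of
$s_0$, persist under small $C^{k+1}$ perturbations of $u_*$.

For a large integer $K$ and a small $\veps>0$ put
\[
 f(s)=f_*(s)+\veps(s-s_0)_+^K\qquad\text{on }[0,m^2].
\]
By continuity at $f_*$, every mollification of $f$ has a solution close to
$u_*$. Lemmas \ref{lem:compact} and \ref{lem:regular} allow us to remove the
mollification. So there is $u\in\calK_m(f)$ with the properties just listed.
Its horizontal points are isolated. After a time translation, one of even
order lies on $t=0$, and on an interval $I\ni0$ all horizontal points lie on
$t=0$. We denote them by $(0,r_j)$. There are two cases:
\begin{itemize}
\item[(a)] The only one is $(0,0)$, and it has order $2$. Put $\beta=3/2$
and $\mu=9/10$.
\item[(b)] Otherwise, put $\beta=1$ and $\mu=1/k$.
\end{itemize}

\emph{Step 2: an upper bound.}
Let $V=\partial_t^KU$. By \eqref{eq:faa},
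\[
 (i\partial_t+\partial_r^2)V=S+Z,\qquad S=g\,1_{\{\rho>s_0\}} .
\]
Here $S$ is the contribution of $\veps(s-s_0)_+^K$ to the terms with
$l\ge K-1$. The function $g\in C^{K-5}$ is odd in $r$, and
$g=-\veps K!\rho_t^KU$ on the level curve. The terms of $Z$ are derivatives
$\partial_t^{k_1}U$, $k_1\le K$, with coefficients which are $C^{1,1}$ in
$t$. So for $0\le s\le2$, $Z$ is locally in $H^s_tL^2_r$ whenever $V$ is.

Let $\chi\in C_c^\infty(I)$. Let $\chi_0(r)$ be a cut-off which equals one on
a large interval, outside of which $u$ is smooth and $\rho<s_0$. Then
\begin{equation}\label{eq:cutoff}
 (i\partial_t+\partial_r^2)(\chi\chi_0V)=\chi S+Z_\chi ,
\end{equation}
where $Z_\chi$ has compact support and the same property as $Z$.

Take the Fourier transform in $(t,r)$, and consider first the region
$|\eta|\le|\omega|^{3/5}$, $|\omega|\gg1$. Away from the horizontal points,
integrate by parts along a vector field $\partial_t+b\,\partial_r$ tangent to
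the level curve. Near them, integrate by parts in $t$. This gives
\begin{equation}\label{eq:Shat}
 \widehat{\chi S}(\omega,\eta)=\frac1\omega\sum_jJ_j+O(|\omega|^{-2-1/k}),
 \qquad J_j=\int e^{-i(\omega T_j(r)+\eta r)}g_j(r)\,dr .
\end{equation}
Here $g_j$ is a cut-off of $\pm i(\chi g)(T_j(r),r)$. We used van der
Corput's lemma for the error. The same lemma gives $J_j=O(|\omega|^{-\mu})$
in case (b). In case (a), $g_j$ is divisible by
$T_j'=(\omega T_j'+\eta)/\omega-\eta/\omega$. Hence
$|J_j|\lesssim|\omega|^{-1}+|\eta||\omega|^{-3/2}\lesssim|\omega|^{-\mu}$
again.

Put $\wti P=1+|\eta|+|\omega+\eta^2|\gtrsim\langle\omega\rangle^{1/2}$. For
compactly supported $w$, Theorem 10.3.2 in \cite{Ho} states that
$w\in H^s_tL^2_r$ if
$\langle\omega\rangle^s\wti P^{-1}(\omega+\eta^2)\widehat w\in L^2$. We claim
that $\langle\omega\rangle^s\wti P^{-1}\widehat{\chi S}\in L^2$ for
$s<\min(1+\mu,17/10)$. In the region above this follows from
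$\int\wti P^{-2}d\eta\lesssim|\omega|^{-1}$. Outside of it, use
$\wti P\gtrsim|\omega|^{6/5}$ and $\chi S\in H^{s'}(\R^2)$ for $s'<1/2$.

So \eqref{eq:cutoff} improves the regularity of $V$ by half a derivative at
a time, up to this limit. We conclude that $Z_\chi\in H^s_tL^2_r$ for some
$s>\beta$. The Fourier transform of the left side of \eqref{eq:cutoff}
vanishes on the parabola $\omega=-\eta^2$. Since $Z_\chi$ has compact support,
\begin{equation}\label{eq:upper}
 \int_\Lambda^{2\Lambda}|\widehat{\chi S}(-\xi^2,\xi)|^2\,\xi\,d\xi
 =o(\Lambda^{-4\beta})\qquad(\Lambda\to\infty).
\end{equation}

\emph{Step 3: a lower bound.}
Take $\chi=1$ near $0$. Then $g_j(r_j)\ne0$ if $r_j\ne0$, and $g_j$ has a
simple zero if $r_j=0$. On the parabola the phase of $J_j$ is
$\xi^2T_j(r)-\xi r$. Its stationary points $r_*$ are at distance
$\sim\ell_j=\xi^{-1/(k_j-1)}$ from $r_j$. There is one if $k_j$ is even. If
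$k_j$ is odd, there are two near one of the points $\pm r_j$ and none near
the other.

Substitute $r-r_j=\ell_jy$. For $k_j=2$ the resulting integral converges to
a non-zero Fresnel integral. For $k_j\ge3$ we apply stationary phase with the
large parameter $\xi\ell_j$. Each stationary point contributes
\[
 (b+o(1))\,\ell_j^{k_j/2}e^{i\Phi(\xi)}\quad(r_j\ne0),\qquad
 (b+o(1))\,\ell_j^{k_j/2+1}e^{i\Phi(\xi)}\quad(r_j=0),
\]
with a constant $b\ne0$ and
\[
 \Phi'(\xi)=-r_j+\big(2/k_j-1+o(1)\big)(r_*-r_j).
\]
An integral without stationary points is $o(\xi^{-1})$.

For two different stationary points, the difference of the functions $\Phi'$
is $(b'+o(1))\xi^{-\vartheta}$ with $b'\ne0$ and $0\le\vartheta\le1/2$. So
the contributions are asymptotically orthogonal on $[\Lambda,2\Lambda]$. The
largest one has size $\xi^{-2}$ in case (a), and size at least $\xi^{-1}$ in
case (b). By \eqref{eq:Shat}, the left side of \eqref{eq:upper} is therefore
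$\gtrsim\Lambda^{-4\beta}$. This is a contradiction.
\end{proof}

To express the conclusion in a closed form, put
\[
 \tau(t,r)=\int_r^\infty|\rho_r(t,r')|\,dr'\lesssim\langle r\rangle^{-2}.
\]
For each $t$ there is a $1$-Lipschitz function $\calP_t$ on $[0,\tau(t,0)]$
with $\rho=\calP_t(\tau)$. We call $u$ \emph{tame} if $\tau(t,0)$ and
$\calP=\calP_t$ do not depend on $t$. In this case $A=\rho(t,0)$ is constant,
and $A>0$ unless $u=0$, by unique continuation. Tameness is preserved under
the limits in Lemma \ref{lem:compact} when $f_n\to f$ in $\calG$. All elements
of the hull of a tame solution have the same $\calP$.

\begin{corollary}\label{cor:tame}
For generic $f\in\calG$, all non-zero non-radiating solutions are tame and
have finite order.
\end{corollary}

\begin{proof}
By Sard's theorem, almost every $s>0$ is a regular value of $\rho$. By Lemma
\ref{lem:level}, its level set consists of finitely many continuous graphs
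$r=X(t)$, $t\in\R$. None of them meets $r=0$, since $\rho$ is even and of
finite order. Different graphs do not cross. Hence
\[
 \tau(t,X(t))=\int_0^\infty\#\{r>X(t):\rho(t,r)=s'\}\,ds'
\]
is constant, and so is $\tau(t,0)$. By finite order, these graphs are dense.
So $\calP_t$ does not depend on $t$.
\end{proof}

\section{The maximum of a non-radiating solution}\label{sec:max}

\begin{lemma}\label{lem:max}
Let $f$ be as in Corollary \ref{cor:tame} and let $u\ne0$ be non-radiating.
Then, for all large $m$,
\begin{equation}\label{eq:top}
 \rho(t,0)=A,\qquad\rho(t,r)\le A-\frac1m\min(r^2,1)\qquad\text{for all }t,r .
\end{equation}
\end{lemma}

\begin{proof}
Note that $\tau$ is strictly decreasing in $r$, so its level sets are
continuous graphs over the $t$-axis. Let $\tau_*=\tau(t,0)$.

\emph{Step 1: the phase.}
Every zero of $u$ lies on a continuous curve of zeros $r=X(t)$. Near a zero
with $U_r\ne0$ we can write $U=(r-X(t))g$ with $g$ continuous and non-zero.
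So $u/\ol u$ extends continuously to such zeros.

Consider a zero with $U_r=0$, in coordinates $(t,y)$ centered there. Give
$t$ degree $2$ and $y$ degree $1$. The lowest Taylor term of $U$ solves the
free equation. It is therefore a non-zero multiple of some
\[
 H=e^{it\partial_y^2}y^n=y^{e}\prod_j(y^2+i\mu_jt),\qquad e\in\{0,1\},\quad\mu_j>0,
\]
since the zeros of the Hermite polynomials are real and simple. On
$t^2+y^4=1$, $H$ and $H_y$ have no common zero. So zeros with $U_r=0$ are
isolated. After rescaling, $u/\ol u$ converges on this curve to a multiple of
$H/\ol H$. That function is even in $y$, so its winding number is zero. Thus
$u/\ol u=e^{2i\theta}$, where $\theta$ is continuous outside a discrete set.

\emph{Step 2: $\calP<A$ on $[0,\tau_*)$.}
This is a statement about $\calP$. By Birkhoff's recurrence theorem we may
therefore replace $u$ by an element of its hull with $u(T_n+\cdot)\to u$ for
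some $T_n\to\infty$. We may also assume that the discrete set misses $t=0$.
Then $\theta(T_n,r)-\theta(T_n,0)$ is bounded for bounded $r$.

Let $\Phi'=f$. The equation implies, where $u\neq0$,
\[
 \partial_t(\rho\theta_r)+\partial_r\big(|u_r|^2+\Phi(\rho)-\rho\theta_t\big)
 =-\frac4r|u_r|^2 .
\]
Since $\rho\,d\theta=\im(\ol u\,du)$, this identity holds everywhere.
Integrate it over $0<t<T_n$, $0<r<X(t)$, where $X$ is a level curve of $\rho$
for a regular value $s$. The increments of $\theta$ along $r=X(t)$ and along
$r=0$ are $O(T_n)$, and they differ by $O(1)$. Hence
\[
 \int_0^{T_n}\!\!\int_0^{X(t)}\frac4r|u_r|^2\,dr\,dt\le C|s-A|\,T_n+O(1),
\]
with $C$ independent of the curve. If $\tau$ is the value of $\tau(t,r)$ on
$X$, then
\[
 (\tau_*-\tau)^2=\Big(\int_0^X|\rho_r|\,dr\Big)^2
 \lesssim\int_0^X\frac4r|u_r|^2\,dr .
\]
So $(\tau_*-\tau)^2\lesssim|\calP(\tau)-A|$ for a dense set of $\tau$, and
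hence for all $\tau$. Since $\calP(0)=0$, the claim follows.

\emph{Step 3: non-degeneracy.}
Near $(0,0)$ put $w=\log(u/u(0,0))-if(A)t$. Then $\re w\le0$ and
$iw_t+\Delta w=-w_r^2-f(\rho)+f(A)$. By finite order, $w$ has a lowest Taylor
term. It solves the free equation, so it equals
\[
 b\,e^{it\Delta}r^{2k}=b\prod_{j=1}^k(r^2+i\mu_jt),\qquad b\ne0,\quad\mu_j>0 .
\]
Its argument runs through an interval of length $k\pi$, while its real part
is non-positive. So $k=1$ and $b<0$. This means that $\rho_{rr}(0,0)<0$. The
same holds for every element of the hull, and \eqref{eq:top} follows by
compactness.
\end{proof}

\section{Exponential decay of tame solutions}\label{sec:decay}

Let $f\in\calG_\delta$ and $u\in\calK_m(f)$. There is $R=R(m,\delta)\ge1$ with
$F=0$ for $r\ge R$. By \eqref{eq:volterra} and the formula before it,
$U(\cdot,R)$ has spectrum in $[0,\infty)$ and
\begin{equation}\label{eq:exterior}
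 U(\cdot,r)=e^{-(r-R)\sqrt D}\,U(\cdot,R),\qquad r\ge R .
\end{equation}
Indeed, the difference of the two sides has spectrum in $\{0\}$. So it is
independent of $t$, affine in $r$, bounded, and zero at $R$.

We say that $u$ has a \emph{gap} $\omega_0>0$ if the spectrum of $U(\cdot,R)$
lies in $[\omega_0,\infty)$. Then $U$ and its derivatives are
$O(e^{-\kappa r})$ for each $\kappa<\sqrt{\omega_0}$, uniformly in $t$.

\begin{lemma}\label{lem:gap}
If $f\in\calG_\delta$, every non-zero tame solution has a gap.
\end{lemma}

\begin{proof}
Formula \eqref{eq:exterior} extends $U$ holomorphically in $t$ to $\im t>0$
and in $r$ to $\re r>R$. The extension is bounded for real $r$, and it is
$O(|r|)$ for $\re r\ge R+1$. Comparing Fourier multipliers gives
\begin{equation}\label{eq:gauss}
 U(t+i\eta,r)=\frac1{\sqrt{4\pi\eta}}\int_\R U(t,r+iy)\,e^{-y^2/4\eta}\,dy .
\end{equation}
By \eqref{eq:gauss} and unique continuation, no element of the hull vanishes
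identically on $r>R$ at any time. In particular, $\tau$ is strictly
decreasing for $r>R$, and $\tau_1=\inf_t\tau(t,R+1)>0$. Choose $R_1\ge R+2$
with $\tau(t,R_1)<\tau_1$ for all $t$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:quasi}
 |u(t,r)|\ge c\,|u(t,r')|^{11}\qquad\text{for }R_1\le r<r' .
\end{equation}
Let $s$ and $s'>0$ be the values of $\rho$ at two such points. Since $u$ is
tame, $\rho$ keeps these values on continuous curves $R+1<X(t)<X'(t)$,
$t\in\R$. If $C_0$ is large, then $X'\le\lambda:=C_0/\sqrt{s'}$. Put
$h=c_0\lambda^{-10}$. It suffices to exclude $\lambda\sqrt s\le h$ for small
$c_0$. In that case $|U|\le h$ on $X$ and $|U|\ge C_0/\lambda$ on $X'$.

Let $w(r)=\lambda^2\tanh(r/\lambda^2)$ and
$M(t,y)=\int_y^\infty w\im(\ol UU_r)\,dr$. This function is bounded. For
$R<y\le\lambda$ the free equation gives the Morawetz identity
\[
 \partial_tM=\int_y^\infty\big(2w'|U_r|^2-\tfrac12w'''|U|^2\big)\,dr
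 +w(y)|U_r(t,y)|^2+O(\lambda|U(t,y)|).
\]
Take $y=X(nh)$ and $nh\le t\le(n+1)h$. Then $|U(t,y)|\lesssim h$, and
$\int_y^\lambda|U_r|^2\gtrsim C_0^2\lambda^{-3}$ by Cauchy--Schwarz. Since
$|w'''|\lesssim\lambda^{-4}$, we get $\partial_tM\ge\lambda^{-3}$.

At time $(n+1)h$ move $y$ to $X((n+1)h)$. The curve $X$ has just visited every
point of the interval $J$ between the two positions. So $|U|\lesssim h$ on
$J$. As $U_{rr}$ is bounded, also $|U_r|\lesssim h/|J|+\sqrt h$ there. The
move thus changes $M$ by
$O(\lambda^2h^{3/2})=O(\sqrt{c_0}\,h\lambda^{-3})$. Hence $M(nh,X(nh))$ grows
linearly in $n$, which is impossible. This proves \eqref{eq:quasi}.

It follows that $U$ has no zeros in $r\ge R_1$. By compactness,
$\inf_t|U(t,R_1)|>0$. Let $\theta$ be a continuous argument of $U$ on
$r\ge R_1$.

\emph{Step 2.} There is $\nu>0$ such that
\begin{equation}\label{eq:winding}
 \theta(t_2,R_1)-\theta(t_1,R_1)\ge\nu(t_2-t_1)-C\qquad(t_1<t_2).
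\end{equation}
Indeed, $U(t+i\eta,\cdot)$ is bounded in $L^2(R,\infty)$, and its second
derivative is $O(1/\eta)$. Hence
\begin{equation}\label{eq:nozero}
 \sup_t|U(t+i\eta,R_1)|\to0\qquad(\eta\to\infty).
\end{equation}
Let $a=\log|U(\cdot,R_1)|$, and let $a_0$ be the bounded harmonic extension
of its values on $\R$. The subharmonic function $a-a_0$ vanishes for $\eta=0$
and is at most $-1$ at some height $\eta_0$. So $a-a_0\le-\eta/\eta_0$ in
between. On the real line this gives
\[
 \theta_t=-\partial_\eta a\ge1/\eta_0-\partial_\eta a_0 .
\]
The integral of $\partial_\eta a_0=-|D|a$ over $[t_1,t_2]$ is
$O(\log(2+t_2-t_1))$, and \eqref{eq:winding} follows.

\emph{Step 3.} We use a standard consequence of Jensen's formula. Let $g$ be
holomorphic with $|g|\le B$ on a neighborhood of a segment, and let $b$ be the
maximum of $|g|$ on the segment. Then the argument of $g$ varies by at most
$C(1+\log(B/b))$ along the segment, with $C$ invariant under dilations.

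In the half-plane $\re r>R+1$, the harmonic measure of the slit $[Y,2Y]$ at
$R_1$ is $\gtrsim1/Y$. The two-constants theorem for $U(t,r)/r$ therefore
gives $\max_{[Y,2Y]}|U(t,\cdot)|\ge e^{-CY}$. Summing over dyadic intervals,
\begin{equation}\label{eq:lag}
 |\theta(t,Y)-\theta(t,R_1)|\le CY\qquad\text{for all }t .
\end{equation}

\emph{Step 4.} Suppose there is no gap. By \eqref{eq:nozero}, $0$ is not an
isolated point of the spectrum, so the spectrum meets every interval
$(0,\omega_1)$. On a compact part of this interval, inverting the multiplier
$e^{-YD-(Y-R)\sqrt D}$ costs at most a factor
$CYe^{(\omega_1+\sqrt{\omega_1})Y}$. Hence there are times $t_Y$ with
\begin{equation}\label{eq:large}
 |U(t_Y+iY,Y)|\ge e^{-o(Y)}\qquad(Y\to\infty).
\end{equation}

Fix $K\ge1$ and $\veps>0$, and let $I_Y=[t_Y-KY,t_Y+KY]$. We claim that
$|U(t,Y)|\ge e^{-\veps Y}$ on $I_Y$ for large $Y$. Suppose this fails at some
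$t\in I_Y$. By \eqref{eq:quasi}, $U(t,\cdot)$ is exponentially small in $Y$
on $[Y,2Y]$. By the two-constants theorem, it is exponentially small on
$Y+i[-Y,Y]$. By \eqref{eq:gauss}, so is $U(\cdot,Y)$ on $t+i[Y,2Y]$. The
two-constants theorem in the variable $t$ now contradicts \eqref{eq:large}.

Let $0<\kappa<1/2$ and $\veps=\kappa^2$. Let $g$ be obtained from $U(\cdot,Y)$
by a smooth frequency cut-off, equal to one for $|\omega|\le\kappa^2$ and to
zero for $|\omega|\ge2\kappa^2$. Then $g$ is entire and
\[
 |g(t)|\le Ce^{2\kappa^2|\im t|},\qquad
 \sup_{t\in\R}|U(t,Y)-g(t)|\le C_\kappa e^{-\kappa Y/2}.
\]
So $U(\cdot,Y)/g\to1$ uniformly on $I_Y$. By the consequence of Jensen's
formula, $\theta(\cdot,Y)$ increases by at most $CK\kappa^2Y$ over $I_Y$. On
the other hand, by \eqref{eq:winding} and \eqref{eq:lag} it increases by at
least $2\nu KY-CY$. For small $\kappa$ and large $K$ this is a contradiction.
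\end{proof}

\section{Counting exponentially decaying solutions}\label{sec:count}

In this section $\norm{\cdot}$ is the norm of $L^2(0,\infty)$.

\begin{lemma}\label{lem:count}
Given $M,R,\omega_0>0$, there is $C_*$ with the following property. Let
$\calN$ have $C^2$ norm at most $M$ on $\{|z|\le M\}$, and let
$0<\veps\le1/2$. Let $\calA$ be a set of $C^2$ functions $U=ru$ such that
\begin{itemize}
\item[(i)] $|u|$, $|U_{rr}|$ and $\norm{U(t)}$ are at most $M$,
\item[(ii)] $|iU_t+U_{rr}+r\calN(u)|\le\veps$ for $r\le R$,
\item[(iii)] \eqref{eq:exterior} holds, and $U(\cdot,R)$ has spectrum in
$[\omega_0,\infty)$.
\end{itemize}
Then $\{U(0):U\in\calA\}$ is covered by at most $\veps^{-C_*}$ sets of
diameter $\veps^{0.9}$.
\end{lemma}

\begin{proof}
By (i) and (iii), the functions $U(0)$ lie in a fixed compact set. So it
suffices to prove the following and iterate it: if $\delta\ge\veps^{0.9}$ is
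small, a subset of diameter $\delta$ is covered by $\delta^{-C}$ sets of
diameter $\delta^{1.04}$. Put $\lambda=\log(1/\delta)$ and $T=K\lambda$, where
$K$ is a large constant chosen below.

By local smoothing, the map which sends $V(0)\in L^2$ and
$g\in L^2([0,1];L^2)$ to the Dirichlet solution of $iV_t+V_{rr}=g$ is compact
into $L^2([0,1]\times[0,R+2])$. By duality,
$g\mapsto\int_0^1e^{-is\partial_r^2}g\,ds$ is compact on sources supported in
$r\le R$.

\emph{Step 1: slow separation.}
Let $\gamma=1/(400K)$. Suppose a class of elements of $\calA$ has diameter at
most $\delta'\ge\delta$ at an integer time. Over the next unit interval, the
differences of the non-linear Duhamel terms lie in $\delta'$ times a fixed
compact set, and the free flow is unitary. So the class splits into
$C_\gamma$ classes of diameter at most $e^\gamma\delta'$ at the next integer
time. We do this forwards and backwards up to $|t|=4T$. This gives
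$\delta^{-C}$ classes, each of diameter $O(\delta^{0.99})$ for $|t|\le4T$.

Fix one class and an element $U_0$ of it. The differences $V=U-U_0$ satisfy
\[
 V_t=iV_{rr}+\calW(t)V+e .
\]
Here $\calW$ is a bounded real-linear multiplication operator, supported in
$r\le R$ and depending only on $U_0$. Interpolation gives
$\norm{V/r}_\infty\lesssim\norm{V}^{2/5}$. So
$\norm{e}\lesssim\norm{V}^{7/5}+\veps$, which is $O(\delta^{1.11})$ for
$|t|\le4T$ and $O(1)$ always.

\emph{Step 2: a Gram matrix.}
Take $d$ differences $V_1,\dots,V_d$ and regard them as a map
$V(t):\C^d\to L^2$. Below, $\delta$ is small depending on $d$, but the
constants do not depend on $d$. Put
\[
 G(t)=\delta^{-1.1}(1-it/T)^{-\lambda},\qquad
 Q=1+|G|^2\re(V^*V),\qquad Y=|G|\,VQ^{-1/2},
\]
with the real part taken entrywise. Then $G$ has spectrum in $[0,\infty)$ and
$|G'/G|\le1/K$. For $|t|\ge4T$ we have $|G|\lesssim\delta^{0.3}(T/t)^2$. So
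$|G|\norm{e}$ tends to zero in $L^1\cap L^\infty(\R)$ as $\delta\to0$. We
write $o(1)$ for such functions of $t$.

As a real-linear map $\R^d\to L^2$, $Y$ is a contraction. Define
\[
 n(t)=\norm{Y}_\HS^2=\tr(1-Q^{-1}),\qquad
 n_0(t)=\norm{1_{\{r<R+2\}}Y}_\HS^2 .
\]
The free flow is unitary, so, with real transposes,
\begin{equation}\label{eq:Qdot}
 Q^{-1/2}Q'Q^{-1/2}=2\frac{|G|'}{|G|}(1-Q^{-1})
 +Y^{\mathsf T}(\calW+\calW^{\mathsf T})Y+o(1).
\end{equation}
This matrix is bounded. Its trace is $O(n)+o(1)$, and its squared
Hilbert--Schmidt norm is $O(K^{-2}n+n_0)+o(1)$.

\emph{Step 3.} For each $\eta>0$,
\begin{equation}\label{eq:local}
 \int_\R n_0\,dt\le\eta\int_\R n\,dt+C_\eta T .
\end{equation}
Indeed, on $[j,j+1]$ the matrices $Q(t)$ and $Q(j)$ are comparable. So up to
constants we may compute $n$ and $n_0$ with $|G(j)|V(t)Q(j)^{-1/2}$ in place of
$Y(t)$. Up to a small error, this is the solution of
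$V_t=iV_{rr}+\calW V$ with the contraction $Y(j)$ as its data. Approximate the
compact solution map from the beginning of the proof by a map of finite
rank. We obtain $\int_j^{j+1}n_0\le\eta\,n(j)+C_\eta$. By Gronwall's
inequality, also $n(j)\lesssim\int_j^{j+1}n+1$. Now sum over $|j|\le4T+1$. The
remaining times contribute $o(1)$.

\emph{Step 4.} If $K$ is large, then
\begin{equation}\label{eq:global}
 \int_\R n\,dt\lesssim\int_\R n_0\,dt+1 .
\end{equation}
This is where the gap enters. Since $Q\ge1$ and $Q-1\in H^1(\R)$, there is a
factorization $Q=\Theta^*\Theta$ such that $\Theta^{\pm1}-1\in H^1(\R)$ have
spectrum in $[0,\infty)$. This is the spectral factorization of positive
matrix functions, in the decomposing algebra $\C+H^1(\R)$, see \cite{GK,CG}.

Put $B=(D\Theta)\Theta^{-1}$. It lies in $L^2$ and has spectrum in
$[0,\infty)$, so $\int\tr B^2\,dt=0$. The matrix
$iB+(iB)^*=(\Theta^*)^{-1}Q'\Theta^{-1}$ is unitarily equivalent to
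\eqref{eq:Qdot}. Therefore
\begin{equation}\label{eq:B}
 2\int\norm{B}_\HS^2=\int\norm{iB+(iB)^*}_\HS^2
 \lesssim K^{-2}\int n+\int n_0+1 .
\end{equation}

Let $Z=GV\Theta^{-1}$. Since $Q^{-1}$ is real and symmetric, we have
$\norm{Z}_\HS^2=n$ and $\norm{1_{\{r<R+2\}}Z}_\HS^2=n_0$. Since
$V^*V\le2\re(V^*V)$, we have $Z^*Z\le2$. For $r\ge R$, the function
$Z(\cdot,r)$ has spectrum in $[\omega_0,\infty)$ and
\[
 DZ=Z_{rr}+(DG/G)Z-ZB .
\]
Let $\chi(r)$ be a cut-off, zero for $r\le R+1$ and one for $r\ge R+2$. Pair
the last equation with $\chi^2Z$, and use
$\re\langle\chi^2Z,Z_{rr}\rangle\le\norm{\chi'Z}_\HS^2$. This gives
\[
 \omega_0\int(n-n_0)\le\int\langle\chi Z,D\chi Z\rangle
 \le C\int n_0+\frac1K\int n+\sqrt2\int n^{1/2}\norm{B}_\HS .
\]
Together with \eqref{eq:B}, this proves \eqref{eq:global}.

\emph{Step 5.} By \eqref{eq:local} and \eqref{eq:global}, $\int n\lesssim T$.
Integrating the trace of \eqref{eq:Qdot} from $-\infty$ to $0$, we find
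\[
 \log\det Q(0)\le C_1\lambda ,
\]
with $C_1$ independent of $d$. Fix $d>10C_1$. If each $V_j(0)$ had distance at
least $\delta^{1.05}$ from the real span of its predecessors, then
$\det Q(0)\ge\delta^{-0.1d}$, which is impossible. So all differences $V(0)$ in
the class are within $\delta^{1.05}$ of a real subspace of dimension less than
$d$. They are therefore covered by $\delta^{-C}$ sets of diameter
$\delta^{1.04}$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigidity}}\label{sec:rigidity}

Let $u$ satisfy \eqref{eq:top}. Near $r=0$ write
\[
 u(t,r)=u(t,0)e^{-W},\qquad W=c(t)r^2+O(r^4),\qquad p=\re W .
\]
With $\theta(t)=\arg u(t,0)$, the equation at $r=0$ reads
\begin{equation}\label{eq:c}
 6c=f(A)-\theta' .
\end{equation}
So $c$ is real, and it has a positive lower bound by \eqref{eq:top}. Put
$\varphi(p)=f(Ae^{-2p})-f(A)$, with Taylor series
$\sum_{j\ge1}\varphi_jp^j$. Then
\begin{equation}\label{eq:W}
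 \Delta W+iW_t-W_r^2=6c+\varphi(p).
\end{equation}
Applied to $uz$, the linearization of \eqref{eq:NLS} at $u$ gives $u\calL z$,
where
\[
 \calL z=\Delta z+iz_t-2W_rz_r-\varphi'(p)\re z .
\]
In particular, $\calL$ is symmetric for the pairing
$\re\iint\rho\,\ol\zeta z\,r^2\,dr\,dt$.

Given $c>0$ and the $\varphi_j$, equation \eqref{eq:W} determines $W$ as a
formal even series in $r$. For a real test function $\chi(t)$, there is also a
unique formal odd series $\zeta=\chi r^{-1}+\zeta_1(t)r+\cdots$ with
$\calL\zeta=0$. Use $(t,p)$ as variables, and define functions $\alpha_j(t)$ by
\begin{equation}\label{eq:alpha}
 \int_\R e^{-2p}\,\frac{r^2\re\zeta}{p_r}\,dt
 =\sum_{j\ge0}p^j\int_\R\chi\,\alpha_j\,dt .
\end{equation}
For example, $\alpha_0=1/(2c)$. We need three lemmas. The first is algebraic
and is proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:alpha}
Each $\alpha_j$ is a polynomial in $c^{-1},c,c',\dots,c^{(j)}$ and
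$\varphi_1,\dots,\varphi_j$. For generic $f\in\calG_\delta$ the following
holds. For every $A>\delta$ and every smooth $c>0$ with $c'(0)\ne0$, the germs
of the $\alpha_j$ at $0$ span a space of infinite dimension.
\end{lemma}

The second lemma shows that suitable changes of $f$ are felt only near the
origin. Let $N$ be a large integer. Choose $H_j\in C_c^\infty((1,2))$ with
\[
 \int H_j(p)p^l\,dp=\delta_{jl},\qquad\int H_j(p)p^{l+1/2}\,dp=0,
 \qquad0\le j,l<N .
\]
For small $\sigma>0$, $J<N$, $a\in\R$ and $x\in[0,1]^{J+1}$, put
\[
 h_{a,x}(s)=\sigma^{6N}H\Big(\frac{a-\frac12\log s}{\sigma}\Big),\qquad
 H=\sum_{j=0}^Jx_jH_j .
\]

\begin{lemma}\label{lem:surgery}
Let $f\in\calG_\delta$, and let $u\in\calK_m(f)$ satisfy \eqref{eq:top} with
$|a-\frac12\log A|\le\sigma^{N+1}$. Then there is a radial $C^2$ function $z$,
supported in $r\lesssim\sqrt\sigma$, such that
\begin{itemize}
\item[(i)] $|\partial_r^lz|\lesssim\sigma^{6N-l/2}$ for $l\le N$,
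\item[(ii)] $\wti u=u(1-z)$ solves \eqref{eq:NLS} with the non-linearity
$f-h_{a,x}$, up to an error $O(\sigma^{7N})$ supported in
$r\lesssim\sqrt\sigma$,
\item[(iii)] for every real $\chi\in C_c^\infty(\R)$,
\[
 \int\chi\re z(t,0)\,dt=\sigma^{6N}\sum_{j=0}^J\sigma^{j+1}x_j
 \int\chi\,\alpha_j\,dt+O(\sigma^{7N}).
\]
\end{itemize}
The bounds are uniform for $f$ in a bounded subset of
$C^{4N+3}([0,(m+1)^2])$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:regular}, $u$ is bounded in $C^{4N}$. By \eqref{eq:top},
$h_{a,x}(\rho)$ is supported in $r\lesssim\sqrt\sigma$. There we use
$y=\sqrt{p/\sigma}$ as the radial variable, so that
$h_{a,x}(\rho)=\sigma^{6N}H(y^2)+O(\sigma^{7N})$. Taylor expansion gives
\[
 \sigma\calL=c(t)\Delta_y+\sum_{k=1}^{N-1}\sigma^k\calL_k+O(\sigma^N).
\]
Here $\calL_k$ is a combination of $y^{2k}\Delta_y$, $y^{2k-1}\partial_y$,
$y^{2k-2}\re$ and, for $k=1$, $\partial_t$. Its coefficients are functions of
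$t$ which involve at most $2k+3$ derivatives of $u$.

Let $\calS_l$ be the space of smooth even functions $\psi$, supported in
$|y|\le2$, with $\int_0^\infty\psi y^{2i}\,dy=0$ for $1\le i\le l$. At each
time, $\calL_k$ maps $\calS_l$ into $\calS_{l-k+1}$. For $l\ge1$, the inverse
of the three-dimensional Laplacian $\Delta_y$ maps $\calS_l$ into
$\calS_{l-1}$. Moreover, $H(y^2)\in\calS_N$. So we can solve
\[
 c\Delta_yz_0=-H(y^2),\qquad
 c\Delta_yz_k=-\sum_{i=1}^k\calL_iz_{k-i}\quad(1\le k<N),
\]
with $z_k(t,\cdot)\in\calS_{N-1-k}$. Put
$z=\sigma^{6N+1}\sum_{k<N}\sigma^kz_k$. Then (i) holds, and
\[
 \calL z=-\sigma^{6N}H(p/\sigma)+O(\sigma^{7N}).
\]
The error in (ii) is $-u(\calL z+h_{a,x}(\rho))+O(\sigma^{12N-1})$, which
proves (ii).

Truncate $\zeta$ after the term $r^{2N-1}$. Then $\calL\zeta=O(r^{2N-1})$ for
$r>0$, and Green's formula gives
\[
 A\int\chi\re z(t,0)\,dt
 =\sigma^{6N}\iint\rho\,H(p/\sigma)\re\zeta\;r^2\,dr\,dt+O(\sigma^{7N}).
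\]
Now (iii) follows from $\rho=Ae^{-2p}$, formula \eqref{eq:alpha}, and the
moments of the $H_j$.
\end{proof}

Fix $m$, $\delta<1/(2m)$ and $\omega_0>0$. For $f\in\calG_\delta$, let
$\calT(f)$ be the set of all $u\in\calK_m(f)$ which satisfy \eqref{eq:top},
have the gap $\omega_0$, and obey $|c'(0)|\ge1/m$. These conditions are
preserved under the limits in Lemma \ref{lem:compact}.

\begin{lemma}\label{lem:empty}
For generic $f\in\calG_\delta$, the set $\calT(f)$ is empty.
\end{lemma}

\begin{proof}
The condition $\calT(f)=\emptyset$ is open. So it suffices to find such $f$
arbitrarily close to a given $f_0$ with the property in Lemma
\ref{lem:alpha}. By Lemma \ref{lem:regular}, we can choose $M$ such that the
bounds in Lemma \ref{lem:count} hold with $M/2$ for all $f$ which are
$C^5$-close to $f_0$ and all $u\in\calT(f)$. Let $C_*$ be the resulting
constant, and fix an integer $n>10(7C_*+2)$.

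By Lemma \ref{lem:alpha} and the compactness of $\calT(f_0)$, there are $J$,
$\eta>0$ and finitely many real $\chi_i\in C_c^\infty((-1,1))$ with
$\int\chi_i=0$ which have the following property. For every
$u\in\calT(f_0)$, the matrix
\[
 \mathsf M_{ij}=\int\chi_i\,\alpha_j\,dt,\qquad0\le j\le J,
\]
has an $n\times n$ minor of modulus greater than $\eta$. Take any
$N\ge100(J+1)$. By compactness again, the same holds for all $u\in\calT(f)$
if $f$ is close to $f_0$ in $C^{4N+3}$.

Let $a$ run through the points of $\sigma^{N+1}\mathbb Z$ in
$[-\frac12\log m-\sigma,\log m+\sigma]$. Put
\[
 f=f_0+\sum_ah_{a,x_a},
\]
where the $x_a$ are independent and uniformly distributed in $[0,1]^{J+1}$.
Then $f\in\calG_\delta$. At each point $O(\sigma^{-N})$ terms are non-zero, so
$\norm{f-f_0}_{C^{4N+3}}\lesssim\sigma^{N-3}$. Since $N$ may be taken as large
as we wish, it remains to show that the probability of $\calT(f)\ne\emptyset$
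tends to zero with $\sigma$.

Every $u\in\calT(f)$ has $1/m\le A\le m^2$, so
$|a-\frac12\log A|\le\sigma^{N+1}$ for some $a$. Fix $a$ and all $x_{a'}$ with
$a'\ne a$. Consider all pairs $(x,u)$, where $x=x_a$ and $u\in\calT(f)$
satisfies this inequality. The non-linearity $f-h_{a,x}$ does not depend on
$x$. So Lemma \ref{lem:count} applies to the functions $\wti u$ from Lemma
\ref{lem:surgery}, with $\veps=C\sigma^{7N}$. It divides the pairs into
$O(\sigma^{-7NC_*})$ classes.

Let $(x,u)$ and $(x^\sharp,u^\sharp)$ be in the same class. By Gronwall's
inequality, $r(\wti u-\wti u^\sharp)=O(\sigma^{6.3N})$ in $L^2$ for $|t|\le1$.
Interpolating with the $C^N$ bounds, we get
\[
 |\wti u(t,0)-\wti u^\sharp(t,0)|\lesssim\sigma^{6.2N}.
\]
Likewise, the functions $c$ of $u$ and $u^\sharp$ differ by $O(\sigma^N)$ in
$C^J$. Their coefficients $\varphi_1,\dots,\varphi_J$ also differ by
$O(\sigma^N)$, and hence so do their matrices $\mathsf M$. Now
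\[
 \log|\wti u(t,0)|=\tfrac12\log A-\re z(t,0)+O(\sigma^{12N}),
\]
and the $\chi_i$ annihilate constants. So Lemma \ref{lem:surgery}(iii) gives
\[
 \Big|\sum_j\mathsf M_{ij}\,\sigma^{j+1}(x_j-x_j^\sharp)\Big|\lesssim\sigma^{N/5}
 \qquad\text{for all }i .
\]

Keep $(x,u)$ fixed and use the large minor of its matrix. It shows that the
parameters $x^\sharp$ of the class lie in a set of measure
$O(\sigma^{n(N/5-J-1)})=O(\sigma^{nN/10})$. Summing over the classes and over
$a$, the probability of $\calT(f)\ne\emptyset$ is
\[
 O\big(\sigma^{-N-1}\,\sigma^{-7NC_*}\,\sigma^{nN/10}\big).
\]
This tends to zero by the choice of $n$.
\end{proof}

\begin{corollary}[$=$Theorem \ref{thm:rigidity} in $\calG$]\label{cor:G}
For generic $f\in\calG$, every non-radiating solution is a standing wave.
\end{corollary}

\begin{proof}
Let $C_m$ be the set of $f\in\calG$ for which some tame $u\in\calK_m(f)$
satisfies \eqref{eq:top} and $|c'(0)|\ge1/m$. This set is closed. Let
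$\delta<1/(2m)$. By Lemma \ref{lem:gap} and Lemma \ref{lem:empty}, applied
with $\omega_0=1,\frac12,\frac13,\dots$, the set $C_m\cap\calG_\delta$ is
meager in $\calG_\delta$. Since the union of these spaces is dense, $C_m$ has
no interior in $\calG$.

Let $f$ be as in Corollary \ref{cor:tame} and outside all $C_m$, and let
$u\ne0$ be non-radiating. Apply Lemma \ref{lem:max} to $u$ and its time
translates. It shows that $c$ is constant. By \eqref{eq:c},
$u(t,0)=e^{i\omega t}u(0,0)$ for some $\omega$. For each $s$, the function
$U(t+s,r)-e^{i\omega s}U(t,r)$ then has zero Cauchy data on $r=0$. By unique
continuation it vanishes, so $u$ is a standing wave.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Let $B_m$ be the set of $f\in\calF$ for which some $u\in\calK_m(f)$ satisfies
\[
 \max_{|t|\le m}\ \min_{\theta\in\R}\norm{u(t)-e^{i\theta}u(0)}_4\ge1/m .
\]
By Lemma \ref{lem:compact}, $B_m$ is closed. By Corollary \ref{cor:G} and the
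density of $\calG$ in $\calF$, it has no interior. Let $f$ lie outside all
$B_m$. Then every non-zero non-radiating solution has the form
$e^{i\theta(t)}u(0)$. By uniqueness and gauge invariance,
$t\mapsto e^{i\theta(t)}$ is a continuous character of $\R$. So $u$ is a
standing wave.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:order}}\label{app:A}

Let $E_m$ be the set of $f\in\calG$ for which there are $u\in\calK_m(f)$ and
$r_0\in[0,m]$ with
\[
 \norm{u(0)}_4\ge1/m,\qquad\rho(0,r_0)\in\{0\}\cup[1/m,\infty),\qquad
 \partial_r^k\rho(0,r_0)=0\quad(k\ge1).
\]
This set is closed, and it suffices to show that it has no interior. Consider
the $f\in\calG$ which have the form
\[
 f(s)=1_{\{s>\delta\}}\,e^{-1/(s-\delta)}P(s)\qquad\text{on }[0,m^2+1],
\]
with $0<\delta<1/m$ and a polynomial $P$. They are dense. We show that for
such $f$, $u(0,\cdot)$ is analytic near every point where $\rho\ne\delta$. If
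$f\in E_m$, it follows that the set of $r$ at which
$\rho(0,\cdot)-\rho(0,r_0)$ vanishes to infinite order is non-empty, open and
closed. Then $\rho(0,\cdot)$ is constant, which is absurd.

\emph{Gevrey regularity in $t$.}
We have $|\calN^{(l)}|\le C^{l+1}l!^2$ on $\{|z|\le m\}$, and $F$ has bounded
support in $r$. Let $a_k,b_k,c_k$ be the sup norms of $\partial_t^kU$,
$\partial_t^ku$, $\partial_t^kF$, each divided by $k!^2$. By \eqref{eq:gain}
and \eqref{eq:divide}, for every dyadic $N$,
\[
 a_k\le(CN)^{k+1}/k!^2+CN^{-1/4}c_k,\qquad
 b_k\lesssim(k+1)^2a_{k+1}+a_k+c_k .
\]
For $0\le\sigma\le1$ and $K\ge2$, put
\[
 S_a=\sum_{k=2}^Kk^2a_k\sigma^{k-1},\qquad
 S_b=\sum_{k=1}^{K-1}b_k\sigma^k,\qquad
 S_c=\sum_{k=1}^Kk^2c_k\sigma^{k-1}.
\]
In Fa\`a di Bruno's formula \eqref{eq:faa} we have $l!\prod k_i!\le k!$ and
$k\le lk_1$. Therefore
\begin{gather*}
 S_c\le(a_1+S_a)\sum_{l\ge1}C^{l+1}l^3S_b^{l-1},\\
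 S_a\le C_N\sigma+CN^{-1/4}S_c,\qquad S_b\le CS_a+C\sigma(a_1+S_c).
\end{gather*}
Fix a small $\beta_0$, then a large $N$, then a small $\sigma_0$. For
$\sigma\le\sigma_0$, the bound $S_b\le\beta_0$ implies $S_b\le\beta_0/2$. By
continuity in $\sigma$, all three sums are bounded at $\sigma_0$, uniformly in
$K$. Hence
\[
 |\partial_t^ku|+|\partial_t^kU|+|\partial_t^kU_r|\le C^{k+1}(2k)! .
\]

\emph{Analyticity in $r$.}
Let $r_0>0$ and $\rho(0,r_0)\ne\delta$, so that $\calN$ is real analytic near
$u(0,r_0)$. The equation $U_{rr}=-iU_t-r\calN(U/r)$ determines the Taylor
series in $r$ at $r_0$ from the Cauchy data. Say that a power series
$\Psi(y,r)$ majorizes a function $g$ at $(t,r_0)$ if
\[
 |\partial_t^k\partial_r^lg(t,r_0)|\le\partial_y^{2k}\partial_r^l\Psi(0,r_0)
 \qquad\text{for all }k,l,
\]
and $\Psi$ has non-negative coefficients. This relation respects products,
because $\binom kj\le\binom{2k}{2j}$.

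So $U-U(t,r_0)$ is majorized by the solution of an equation
$\Psi_{rr}=\Psi_{yy}+\mathcal M(r,\Psi)$ with analytic $\mathcal M$ and
analytic data. By the Cauchy--Kovalevskaya theorem,
\[
 |\partial_t^k\partial_r^lU(t,r_0)|\le C^{k+l+1}(2k+l)!
\]
for $t$ near $0$. The Taylor series in $r$ therefore converges to a smooth
solution with the same Cauchy data. By unique continuation, it equals $U$.

For $r_0=0$, apply the same argument to $u$. Since
$\Delta r^{l+2}=(l+2)(l+3)r^l$, the recursion for the Taylor coefficients is
majorized by the one with $\partial_r^2$ in place of $\Delta$.\qed

\section{Proof of Lemma \ref{lem:alpha}}\label{app:B}

Replace $r^2$ and $W$ by $\veps r^2$ and $\veps W$ in \eqref{eq:W}, in
$\calL\zeta=0$ and in \eqref{eq:alpha}. Then $\varphi_i$ acquires a factor
$\veps^i$. Each time derivative, the terms $W_r^2$ and $2W_r\zeta_r$, and the
exponent in $e^{-2p}$ acquire a factor $\veps$. The function $\alpha_j$ is the
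coefficient of $\veps^j$.

So $\alpha_j$ is a polynomial of the stated kind. In each of its monomials,
the number of time derivatives plus the sum of the indices of the factors
$\varphi_i$ is at most $j$. The monomials with equality are unchanged if we
omit $W_r^2$, $2W_r\zeta_r$ and $e^{-2p}$. We compute two families of them.

\emph{The highest derivative.}
By parabolic scaling, $c^{(j)}$ occurs in $\alpha_j$ only in a term
$\kappa_jc^{-j-2}c^{(j)}$. To find $\kappa_j$ we may take $\varphi=0$. The
reduced equations then have the solutions
\[
 W=6\sum_k\frac{r^{2k+2}D^kc}{(2k+3)!},\qquad
 \zeta=\sum_k\frac{r^{2k-1}D^k\chi}{(2k)!}.
\]
The primitive of \eqref{eq:alpha} with respect to $p$ is
$\iint_{\{\re W<p\}}r^2\re\zeta\,dr\,dt$. Its derivative at $c=1$ in the
direction $\cos t$ equals
\[
 -3\sum_{l,l'\ge0}\frac{p^{2l+2l'+1}}{(4l)!\,(4l'+3)!}\int\chi\cos t\,dt .
\]
Hence $\kappa_j\ne0$ for all even $j$.

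\emph{The highest power of $\varphi_j$.}
Let $j\ge2$. The degree of $\alpha_{lj}$ in $\varphi_j$ is at most $l$, and
the coefficient of $\varphi_j^l$ is $\kappa_{j,l}c^{-l-1}$. The constants are
given by
\[
 \sum_l\kappa_{j,l}p^{lj}=\frac{r^2\zeta}{p_r},\qquad
 \Delta p=6+p^j,\qquad\Delta\zeta=jp^{j-1}\zeta,
\]
where $p$ and $r\zeta$ are even in $r$, with values $0$ and $1$ at the origin.
We claim that $\kappa_{j,l}\ne0$ for infinitely many $l$.

The solution $p$ increases to infinity at a finite radius, since $j\ge2$. The
positive functions $Z=r\zeta$ and $Y=rp_r$ satisfy
\[
 Z''=jp^{j-1}Z,\qquad Y''=(jp^{j-1}+2r^{-2})Y .
\]
Their Wronskian shows that $Z/Y$ decreases. So $r^2\zeta/p_r=r^2Z/Y$ stays
bounded as $p\to\infty$. If the series were a polynomial, it would therefore
be constant, by analytic continuation. But a direct expansion gives
\[
 \kappa_{j,1}=\frac14\Big(\frac1{2j-1}-\frac1{2j+3}\Big)\ne0 .
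\]
This proves the claim.

\emph{Counting conditions.}
Suppose that $c'(0)\ne0$ and that the germs of the $\alpha_j$ span a space of
dimension less than $d$. Then for some even $J\le2d$, $\alpha_J$ is a linear
combination of $\alpha_2,\alpha_4,\dots,\alpha_{J-2}$. Since $\kappa_J\ne0$,
this relation can be solved for $c^{(J)}$. Let $y$ collect the coefficients of
the combination and the numbers $c(0),\dots,c^{(J-1)}(0)$. These are at most
$2J$ real parameters. All derivatives of $c$ at $0$ are polynomials in $y$,
$1/c(0)$ and $\varphi_1,\dots,\varphi_J$.

For $j>J$, choose $1\le l_1<\dots<l_d$ with $\kappa_{j,l_i}\ne0$. The
Wronskian of $\alpha_{l_1j},\dots,\alpha_{l_dj}$ vanishes at $t=0$. This is an
algebraic equation in $y$ and $\varphi_1,\dots,\varphi_{l_dj}$. As a polynomial
in $\varphi_j$, its leading coefficient is $\prod_i\kappa_{j,l_i}$ times the
Wronskian of the functions $c^{-l_i-1}$. This coefficient is non-zero because
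$c'(0)\ne0$.

Do this for $2J+2$ values of $j$ with disjoint blocks of indices $[j,l_dj]$,
and let $L$ be the last index. For all values of the earlier variables, each
equation restricts the variables of its own block to a proper algebraic
subset. So the equations define a set of codimension at least $2J+2$.
Eliminating $y$, we find that $(\varphi_1,\dots,\varphi_L)$ lies in a
semi-algebraic set $\Sigma_{d,J}\subset\R^L$ of codimension at least two. This
set does not depend on $f$ or $A$.

For given $f$, the map $A\mapsto(\varphi_1,\dots,\varphi_L)$ is a curve. Fix a
compact interval in $(\delta,\infty)$. Add to $f$ a polynomial in $\log s$ of
degree $L$, cut off outside a neighborhood of this interval. The dependence of
$(\varphi_1,\dots,\varphi_L)$ on the polynomial is submersive. So for almost
every polynomial, the curve misses $\Sigma_{d,J}$ on this interval. Missing a
compact subset of $\Sigma_{d,J}$ is an open condition. As there are countably
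many sets $\Sigma_{d,J}$, each $\sigma$-compact, the curve of a generic
$f\in\calG_\delta$ misses all of them.\qed

\end{document}
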